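# Graph, String and Matroid Parameters: Linear Layouts of Width $k$ in Time $2^{O(k\log^2k)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The pathwidth, cutwidth and linear rank-width of a graph, the locality number of a word, and the trellis-width of a linear code are all instances of one parameter, the path-width of a subspace arrangement. For each of them, the published algorithms that decide whether the width is at most $k$ have a parameter dependence of $2^{O(k^2)}$ or worse. We give a deterministic algorithm that finds a layout of width at most $k$, or reports that none exists, in time $2^{O(k\log^2 k)}$ times a polynomial. It works over every field, and the bound does not depend on the field.

The algorithm is a dynamic program whose tables are vector spaces with distinguished subspaces. It replaces each table by its smallest retract. Most of the paper is devoted to showing that this retract is small.

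## 1 Introduction

Many structural parameters ask for an ordering of the parts of an object in which each prefix interacts little with the remainder. Casel, Day, Fleischmann, Kociumaka, Manea and Schmid [7] showed how closely three of them are related: the cutwidth and pathwidth of graphs, and the locality number of words. In particular, their reductions make the locality number fixed-parameter tractable, with a running time inherited from cutwidth. This raises the question of how fast such parameters can be computed.

We study the question in a setting that contains all three. A *subspace arrangement* is a finite family $(V_e)_{e\in E}$ of subspaces of $\mathbb F^d$. For $T\subseteq E$, put $\langle T\rangle=\sum_{e\in T}V_e$ and
$$f(T)=\dim\big(\langle T\rangle\cap\langle E\setminus T\rangle\big).$$
A *layout* is an ordering of $E$. Its *width* is the largest value of $f$ on a prefix, and the *path-width* of the arrangement is the least width of a layout.

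For example, give each vertex of a graph the span of the unit vectors of its incident edges. Then $f$ counts crossing edges, and we obtain cutwidth. If the $V_e$ are spanned by the columns of a generator matrix, we obtain the trellis-width of a linear code. This equals the path-width of its matroid and determines the smallest state space for trellis decoding.

### 1.1 Known Results and Open Questions

All these parameters are NP-hard to compute (see [7, 15]). Cutwidth and pathwidth can be approximated within $O(\log n)$ [1], improving on [2], but not within any constant unless $\mathsf P=\mathsf{NP}$ [6].

The fastest exact parameterised algorithms rest on the *typical sequences* of Bodlaender and Kloks [5]. They take time $2^{O(k^2)}n$ for pathwidth [11] and for cutwidth [21]; see also [12]. Jeong, Kim and Oum [14] extended the method to arrangements over a fixed finite field, and thereby to trellis-width and linear rank-width. Their bound is exponential in $k^2\log|\mathbb F|$. Its dependence on $n$ was recently improved in [8]. Over arbitrary fields, one can use Nagamochi's $n^{O(k)}$ algorithm [19]. For branch-width, the tree-like analogue, Korhonen and Oum [17] obtain $2^{O(k^2)}n^{O(1)}$ even in the oracle model.

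To our knowledge, no published exact algorithm for any of our five parameters has a subquadratic exponent. The square arises for two reasons. First, a boundary of size $k$ cuts a partial layout into $\Theta(k)$ segments, and each needs $\Theta(k)$ bits. Second, even over $\mathbb F_2$, a boundary of dimension $k$ has $2^{\Theta(k^2)}$ subspaces, so its possible states cannot be listed.

### 1.2 Our Contributions

**Theorem 1.1.** *There is a deterministic algorithm that, given $k$ and a subspace arrangement of input size $n$ over any field, finds a layout of width at most $k$ or reports that there is none. It uses $2^{O(k\log^2k)}n^{O(1)}$ elementary steps and field operations, where the implied constants are absolute.*

**Corollary 1.2.** *Whether the linear rank-width, pathwidth or cutwidth of a graph, the locality number of a word, or the trellis-width of a linear code is at most $k$ can be decided in time $2^{O(k\log^2k)}n^{O(1)}$.*

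The proof has three ingredients.

- **Tables that minimise themselves.** We phrase the problem as undirected reachability and linearise it over $\mathbb F_2$. A smallest equivalent table can then be computed by linear algebra, so the analysis only has to show that a small one exists. Reducing tables by linear algebra goes back to the rank-based approach [4]. Here the reduction comes from endomorphisms.
- **Few atoms.** After irrelevant elements are removed, any $s$ cuts of order $O(k)$ divide the ground set into only $(sk)^{O(1)}$ parts.
- **Few stable cuts.** Every cut can be moved to a *stable* one, consistently for adjacent cuts. There are only $2^{O(k\log^2 k)}$ stable cuts of order $O(k)$.

### 1.3 Organisation of the Paper

Section 2 gives definitions and states the structural result, Theorem 2.4. Section 3 derives the algorithm and its consequences from it. Sections 4, 5 and 6 prove Theorem 2.4. Section 7 lists open questions.

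## 2 Preliminaries

### 2.1 Matrix Functions, Paths and Walks

Let $P$ be a matrix each of whose rows and columns belongs to one element of $E$. Its *matrix function* is
$$f(T)=\operatorname{rank}P[T,E\setminus T]+\operatorname{rank}P[E\setminus T,T].$$
These are exactly the functions of arrangements. Given an arrangement, choose bases of the $V_e$, choose a basis of $\langle E\rangle$ among these vectors, and write all the vectors in the form $[I\mid P]$. Conversely, the columns of $[I\mid P]$ define an arrangement.

The function $f$ is symmetric and submodular. In particular, $f(S\cap T)$, $f(S\cup T)$ and $f(S\setminus T)$ are at most $f(S)+f(T)$. Thus path-width at most $k$ implies $f(\{e\})\le2k$ for every $e$. The arrangement is *connected* if $f$ is positive on all nonempty proper subsets.

We write $T+e$ for $T\cup\{e\}$. A *step* $(T,e)$, where $e\notin T$, has the *ends* $T$ and $T+e$. A *path* from $A$ to $B\supseteq A$ is a possibly empty sequence of steps that adds the elements of $B\setminus A$. A *walk* may also remove single elements. A set $T$ *splits* $Q$ if it contains some but not all elements of $Q$.

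### 2.2 Submodular Basics

Write $[A,B]=\{U:A\subseteq U\subseteq B\}$. If $B$ minimises $f$ on $[A,B]$, we call $B$ *minimal over* $A$. If $A$ does, we call $A$ a *flat* of $B$. For $T\subseteq S$, let $\operatorname{rk}_S(T)$ be the minimum of $f$ on $[T,S]$, and let $\operatorname{hull}_S(T)$ be the smallest minimiser. The function $\operatorname{rk}_S$ is monotone and submodular.

**Lemma 2.1.**
1. *If $B$ is minimal over $A$ and $T\supseteq A$, then $f(T\cup B)\le f(T)$. If $A$ is a flat of $S$ and $T\subseteq S$, then $f(T\cap A)\le f(T)$.*
2. *Both relations are transitive. A union of sets minimal over $A$ is minimal over $A$.*
3. *Let $A$ be a flat of $S$. For $T\subseteq A$ we have $\operatorname{rk}_A(T)=\operatorname{rk}_S(T)$ and $\operatorname{hull}_S(T)\subseteq A$. For $S'\subseteq S$, the set $A\cap S'$ is a flat of $S'$.*

*Proof.* Part 1 is the submodular inequality combined with $f(T\cap B)\ge f(B)$, respectively $f(T\cup A)\ge f(A)$. Parts 2 and 3 follow by applying it to an arbitrary member of the interval concerned. ∎

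The next argument is due to Bienstock and Seymour [3].

**Lemma 2.2.** *If there is a walk from $T_0$ to $E$ inside $[T_0,E]$ on which $f\le k$, then there is such a path.*

*Proof.* Consider sequences $T_0,\dots,T_m=E$ in $[T_0,E]$, of the same length as the walk, with $f(T_i)\le k$ and $|T_i\setminus T_{i-1}|\le1$. Choose one minimising $\sum f(T_i)$, and then $\sum|T_i|$. Since $T_i$ could be replaced by $T_{i-1}\cup T_i$, we have $f(T_{i-1}\cup T_i)\ge f(T_i)$. Hence $f(T_{i-1}\cap T_i)\le f(T_{i-1})$. Since $T_{i-1}$ could be replaced by this intersection, $T_{i-1}\subseteq T_i$. ∎

### 2.3 Domination and Compressions

Let $\kappa\ge2$. A *$\kappa$-instance* consists of a matrix function $f$ on $E$ of path-width at most $\kappa$, and a set $W\subseteq E$ such that $f(W)\le\kappa$ and $f$ is positive on all nonempty subsets of $W$. We think of $W$ as the part already processed by a dynamic program. A set $T\subseteq W$ is *low* if $f(T)\le\kappa$ and $f(W\setminus T)\le\kappa$. A step is low if both its ends are.

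Let $\preceq$ be the preorder on subsets of $W$ generated by two rules:

- $T'\preceq T$ if $T'\supseteq T$ and $f(T')\le f(T)$;
- $T'\preceq T$ if $T'\subseteq T$ and $f(W\setminus T')\le f(W\setminus T)$.

By submodularity and symmetry, $T'\preceq T$ implies $f(T'\cup L)\le f(T\cup L)$ for all $L\subseteq E\setminus W$. In particular, $T'$ is low if $T$ is. For pairs of sets, $q'\preceq q$ means that each member of $q'$ is $\preceq$ some member of $q$.

**Definition 2.3.** An *$N$-compression* of an instance consists of a map $\rho$ defined on the low sets and at most $N$ *links* $(A,A',q)$, where $q$ is a pair of low sets, such that:

1. $\rho$ takes at most $N$ values, fixes $\emptyset$ and $W$, and satisfies $\rho(T)\preceq T$;
2. for each link, $A$ and $A'$ are joined by a walk in which every set is $\preceq$ a member of $q$;
3. for each low step $(T,e)$, the sets $\rho(T)$ and $\rho(T+e)$ are joined by a sequence of links with $q\preceq\{T,T+e\}$.

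**Theorem 2.4.** *Every $\kappa$-instance has an $N$-compression with $N=(|W|+1)\,2^{O(\kappa\log^2\kappa)}$.*

## 3 The Algorithm

In this section we assume Theorem 2.4. The algorithm never constructs a compression.

### 3.1 Labels

For $W\subsetneq E$, let $B=\langle W\rangle\cap\langle E\setminus W\rangle$. The *label* of $T\subseteq W$ is $(X,Y,c)$. Here $X=\langle T\rangle\cap B$ and $Y=\langle W\setminus T\rangle\cap B$, while $c$ is the value of $T$ in the arrangement on $W$ taken modulo $B$. Then
$$f(T)=c+\dim X,\qquad f(W\setminus T)=c+\dim Y.\tag{1}$$
We order labels by
$$(X,Y,c)\le(X',Y',c')\iff c+\dim\frac{X}{X\cap X'}+\dim\frac{Y}{Y\cap Y'}\le c',$$
and compare pairs of labels as we compared pairs of sets. A label is stored as a set $T$ that has it, so comparisons take polynomial time.

**Lemma 3.1.**
1. *If $T'\preceq T$, then the label of $T'$ is at most that of $T$.*
2. *Let $W$ be the disjoint union of $W_1$ and $W_2$, and let $T_i\subseteq W_i$ have label $p_i=(X_i,Y_i,c_i)$ with respect to $W_i$. The label $(X,Y,c)$ of $T_1\cup T_2$ is a monotone function $p_1*p_2$ of these labels, and $c\ge c_1,c_2$.*

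*Proof.* Part 1 follows from (1), since $X$ grows and $Y$ shrinks when $T$ grows.

For part 2, let $B_i$ be the boundary space of $W_i$ and put $B^*=B_1+B_2$. Suppose that $t_i\in\langle W_i\rangle$ and that $t_1+t_2$ lies in $B$ or in $B^*$. Then $t_i\in\langle E\setminus W_i\rangle$, so $t_i\in B_i$. Hence $B\subseteq B^*$, and the label of $T_1\cup T_2$ computed with $B^*$ in place of $B$ is
$$(X^*,Y^*,c^*)=(X_1+X_2,\;Y_1+Y_2,\;c_1+c_2).$$
This is monotone in $p_1$ and $p_2$. Moreover, $X=X^*\cap B$, $Y=Y^*\cap B$, and
$$c=c^*+\dim X^*/X+\dim Y^*/Y-\dim B^*/B.$$
This second map is also monotone, because all subspaces $U,U'$ satisfy
$$\dim\frac{U}{U\cap U'\cap B}\le\dim\frac{U}{U\cap U'}+\dim\frac{U'}{U'\cap B}.$$
Finally, $c$ is computed after contracting $E\setminus W$, and $c_i$ after contracting $E\setminus W_i$. Contraction does not increase connectivity. ∎

### 3.2 Systems

A *system* consists of a vector space $Z$ over $\mathbb F_2$, two marked vectors $a,b\in Z$, and two lists of vectors. Each *state vector* carries a label, and each *link vector* carries a pair of labels. All labels have $c\le k$. Let $\operatorname{St}(p)$ be the span of the state vectors with label at most $p$. Define $\operatorname{Lk}(q)$ likewise for link vectors.

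A *homomorphism* is a linear map that preserves the marked vectors and maps each $\operatorname{St}(p)$ and $\operatorname{Lk}(q)$ into its counterpart. It suffices to check this on the listed vectors. Two systems are *equivalent* if there are homomorphisms in both directions.

The *full system* $\Sigma(W)$ has a basis vector $[T]$ for each $T\subseteq W$, and the marks $[\emptyset]$ and $[W]$. Its state vectors are the $[T]$, and its link vectors are the $[T]+[T+e]$. They carry their natural labels, and are omitted if one of these has $c>k$.

The *product* of systems for $W_1$ and $W_2$ lives on $Z_1\otimes Z_2$, with marks $a_1\otimes a_2$ and $b_1\otimes b_2$. Its state vectors are the products of two state vectors. Its link vectors are the products of a link vector and a state vector. Labels are combined by $*$, and entries with $c>k$ are discarded. By Lemma 3.1, the product of $\Sigma(W_1)$ and $\Sigma(W_2)$ is $\Sigma(W_1\cup W_2)$, and tensor products of homomorphisms are homomorphisms. So products respect equivalence.

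**Lemma 3.2.** *Given a system, one can compute in polynomial time an equivalent system whose dimension and list lengths are at most those of every equivalent system.*

*Proof.* The linear maps $Z\to Z$ that preserve all $\operatorname{St}(p)$ and $\operatorname{Lk}(q)$ and send $a,b$ to zero form an algebra $\mathcal I$. We compute a basis of $\mathcal I$ by solving linear equations.

Suppose some basis element $\varphi$ is not nilpotent, and let $m=\dim Z$. The projection $\pi$ onto $\ker\varphi^m$ along $\operatorname{im}\varphi^m$ is a polynomial in $\varphi$ and fixes $a,b$. Applying $\pi$ to the space and the lists therefore gives an equivalent system of smaller dimension.

Repeat until all basis elements are nilpotent. By a theorem of Wedderburn [22], a finite-dimensional associative algebra with a basis of nilpotent elements is nilpotent. Every endomorphism lies in $1+\mathcal I$, so every endomorphism is now an automorphism.

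Finally, repeatedly delete any listed vector that is spanned by the other vectors of its list with no larger label. Afterwards, the number of link vectors with label equivalent to $q$ equals the dimension of $\operatorname{Lk}(q)$ modulo the sum of the $\operatorname{Lk}(q')$ with $q'$ strictly below $q$. Any list defining the same subspaces needs at least that many. The same holds for state vectors.

Now take an equivalent system, with homomorphisms $\alpha$ to it and $\beta$ back. Since $\beta\alpha$ is an automorphism, $\beta$ maps onto $Z$ and onto each $\operatorname{St}(p)$ and $\operatorname{Lk}(q)$. Thus the images of its lists define our subspaces, which proves the bounds. ∎

### 3.3 Proof of Theorem 1.1

We add the elements one at a time and maintain a layout of width at most $k$. If the new element has $f(\{e\})>2k$, we reject. Otherwise, appending it gives a layout of width at most $3k$. Connected components can be found by Gaussian elimination and treated separately. So assume that the arrangement is connected and has a known layout of width at most $3k$.

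It suffices to decide, for a nonempty $T_0\subseteq E$, whether there is a path from $T_0$ to $E$ on which $f\le k$. A layout can then be built with $|E|^2$ such tests.

Let $W_i$ consist of the first $i$ elements of the known layout that lie outside $T_0$. We may assume $f(T_0)\le k$, so $f(W_i)\le4k$. Hence $(f,W_i)$ is a $\kappa$-instance for $\kappa=5k+2$, and every set with $c\le k$ is low. We compute a system equivalent to $\Sigma(W_i)$ by multiplying the previous system with the full system of the next element and applying Lemma 3.2.

To bound its size, take an $N$-compression of $W_i$. Form a system with the state vectors $[\rho(T)]$ and, for each link $(A,A',q)$, the vector $[A]+[A']$ carrying the labels of $q$. Omit entries with $c>k$. This system has dimension at most $3N$. Its inclusion into $\Sigma(W_i)$ is a homomorphism by Definition 2.3(2). In the other direction, map $[T]$ to $[\rho(T)]$ if $c\le k$, and to zero otherwise. This is a homomorphism by (1) and (3) of that definition. All our systems therefore have size $O(N)$.

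At the end, $W=E\setminus T_0$ and $f(T_0\cup T)=f(W\setminus T)=c+\dim Y$. By Lemma 2.2, the desired path exists exactly when, in $\Sigma(W)$, the vector $a+b$ is spanned by the link vectors both of whose labels satisfy $c+\dim Y\le k$. These labels form a down-closed set, so the test has the same outcome in equivalent systems. ∎

### 3.4 Consequences

*Proof of Corollary 1.2.* Cutwidth, also for multigraphs, and trellis-width were treated in Section 1. For a word $\alpha$, Casel et al. [7, Lemma 4.1] construct a multigraph whose cutwidth is at most $2k$ exactly when $\alpha$ is $k$-local.

For linear rank-width, let $V_v$ be spanned by the unit vector of $v$ and the column of $v$ in the adjacency matrix over $\mathbb F_2$. Then $f$ is twice the cut-rank function [14].

For the pathwidth of a graph with at least one edge, we use the standard device of doubling the edges. Give both copies of an edge the span of the unit vectors of its endpoints. Then $f$ counts the vertices incident with both sides. Ordering the edges along a path decomposition of width $k$ gives a layout of width at most $k+1$. Conversely, the vertex sets counted at the prefixes of a layout form a path decomposition of the non-isolated vertices, since both endpoints are counted after the first copy of an edge. So the arrangement has path-width one more than the graph. ∎

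## 4 Stable Sets

Fix a $\kappa$-instance. The idea of this section is as follows. Suppose that every way of building a set $S$ must cross a barrier of height $h$. Then anything that could be added at that moment, across a barrier no higher and at no lasting cost, may as well belong to $S$. The individual exchanges are those of the commitment lemmas of Tamaki [20] and Nagamochi [19]. We need a version that depends only on $S$ and not on how $S$ was reached.

### 4.1 Drops

To break ties, fix distinct numbers $\eta_e\in(0,1)$. The *height* of a step $(T,e)$ is $\max\{f(T),f(T+e)\}+\eta_e$. Its *drop in* $S\supseteq T+e$ is its height minus $\operatorname{rk}_S(T+e)$. The drop of a path to $S$ is the largest drop in $S$ of one of its steps, or $-\infty$ if it has none. By Lemma 2.1(3), drops in a flat of $S$ equal drops in $S$.

**Lemma 4.1.** *Consider a path from $A$ to $S$.*
1. *(Restriction.) Intersecting its sets with $S'\subseteq S$ gives a path to $S'$. No surviving step gets a larger drop.*
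2. *(Lifting.) Let $V\in[A,S]$ satisfy $f(V)=\operatorname{rk}_S(A)$. Uniting its sets with $V$ gives a path from $V$ to $S$. No surviving step gets a larger height or drop.*

*Proof.* Let $T^*$ be an end of a step $(T,e)$ with $e\in S'$, and let $U\in[(T+e)\cap S',S']$. Then $T^*\cap U=T^*\cap S'$, so
$$f(T^*\cap S')-f(U)\le f(T^*)-f(T^*\cup U)\le f(T^*)-\operatorname{rk}_S(T+e).$$
Part 2 follows from Lemma 2.1(1) and the monotonicity of $\operatorname{rk}_S$. ∎

Restricting an optimal layout shows that every set has a path from $\emptyset$ of drop less than $\kappa+1$.

**Lemma 4.2.** *Let $A$ be a flat of $S$ and let $h\in\mathbb R$. Among the flats of $S$ that contain $A$ and have a path to $S$ of drop less than $h$, there is a smallest one, $D_h(A,S)$. The set $D_h(S)=D_h(\emptyset,S)$ grows with $S$ and shrinks as $h$ grows. Moreover, $S$ has a* canonical path *from $\emptyset$, in which every step of drop at least $h$ lies inside $D_h(S)$, for all $h$.*

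*Proof.* Let $D,D'$ be two such flats. Then $D\cap D'$ is a flat of $D$, hence of $S$. Restrict the path from $D'$ to the set $D$, and continue with the path from $D$. This shows that $D\cap D'$ also qualifies. Monotonicity in $S$ follows by restriction, and monotonicity in $h$ is clear.

For the canonical path, join consecutive distinct sets $D'\subset D$ of the chain $(D_h(S))_h$ by a path of least drop. If $D_h(S)\subseteq D'$, then $D'$ has a path to $S$ of drop less than $h$. By restriction, the chosen path from $D'$ to $D$ also has drop less than $h$. ∎

The *seeds* of a path to $D$ are the elements whose addition increases $\operatorname{rk}_D$.

**Lemma 4.3.** *Let $A$ be a flat of $D$, and take a path from $A$ to $D$ of drop at most $h$. It has at most $f(D)-f(A)$ seeds, and together with $A$ they have rank $f(D)$. If $C$ contains $A$ and the seeds, then $f(C\cup D)\le f(C)$, and uniting the path with $C$ gives heights at most $f(C)+h$.*

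*Proof.* Since $\operatorname{rk}_D$ is monotone and submodular, induction shows that every set $T$ on the path has the same rank as $A$ together with the seeds in $T$. Thus $f(C\cap T)\ge\operatorname{rk}_D(T)$. If $(T,e)$ is a step with $e\notin C$, then $\operatorname{rk}_D(T+e)=\operatorname{rk}_D(T)$. So both its ends satisfy $f(C\cup T^*)\le f(C)+f(T^*)-\operatorname{rk}_D(T+e)$. Likewise, $f(C\cap D)\ge f(D)$ gives $f(C\cup D)\le f(C)$. ∎

### 4.2 Moves and Saturation

An *$h$-move* from $A$ is a nonempty path inside $W$ that has heights at most $f(A)+h$ and ends in a set $B$ with $f(B)\le f(A)$. It is *simple* if $B$ is minimal over $A$ and $A$ is a flat of the set preceding $B$. A set with no $h$-move is *$h$-closed*. For example, $\emptyset$ is $h$-closed for all $h$.

**Lemma 4.4.** *A set with an $h$-move has a simple one. Uniting a simple $h$-move from $A$ to $B$ with a set $C\in[A,W]$ not containing $B$ gives an $h$-move from $C$. Consequently, $A$ has a smallest $h$-closed superset $K_h(A)$. It is reached by simple $h$-moves and is minimal over $A$.*

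*Proof.* Let $T$ be the first set of the move such that $[A,T]$ contains a set other than $A$ of value at most $f(A)$. Restrict the move to the largest minimiser on $[A,T]$. Heights do not increase, by Lemma 2.1(1), and the result is simple.

For the second claim, a step $(T,e)$ with $e\notin C$ has $f(C\cap T)\ge f(A)$. So both its ends satisfy $f(C\cup T^*)\le f(C)+f(T^*)-f(A)$. Also $f(C\cup B)\le f(C)$.

Hence simple moves starting at $A$ never leave an $h$-closed superset of $A$, and the last claims follow. ∎

Call $S\subseteq W$ *saturated* if $K_h(D_h(S))\subseteq S$ for all $h$. By monotonicity, intersections of saturated sets are saturated. Let $\Gamma(T)$ be the smallest saturated superset of $T$.

We can reach $\Gamma(T)$ as follows. While the current set $S$ has $K_h(D_h(S))\not\subseteq S$ for some $h$, follow the simple moves from $D_h(S)$ and add to $S$ the end of the first one that leaves $S$. Each new set is minimal over the previous one. So $\Gamma(T)$ is minimal over $T$, and $\Gamma(T)\preceq T$.

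**Lemma 4.5.** *Let $A$ be saturated, let $e\in W\setminus A$, and let $H$ be the height of $(A,e)$. There is a path from $A+e$ to $\Gamma(A+e)$ with heights at most $H$.*

*Proof.* Run the above procedure from $A+e$. Suppose that $S$ has been reached with heights at most $H$ and that the next extension uses the value $h$. If $f(S)+h\le H$, Lemma 4.4 extends the path as required. So assume $f(S)+h>H$. We show that $D_h(S)\subseteq D_h(A)$. This gives $K_h(D_h(S))\subseteq A$, contrary to the choice of $h$.

We may assume $D_h(S)\ne\emptyset$. Concatenate the canonical path of $A$, the step $(A,e)$, and the path to $S$. Let $(T,x)$ be the last step whose drop in $S$ is at least $h$. Since $S$ is minimal over $A+e$, all steps from $(A,e)$ onwards have drop at most $H-f(S)<h$. So $(T,x)$ belongs to the canonical path.

Put $V=\operatorname{hull}_S(T+x)$. Lifting the later steps shows that $D_h(S)\subseteq V$. Restricting them gives a path from $T+x$ to $V$ with heights below $f(V)+h$, which is at most the height of $(T,x)$.

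Let $d$ be the drop of $(T,x)$ in $A$, and let $V_A=\operatorname{hull}_A(T+x)$. Then $V_A\subseteq D_d(A)$, so $C=K_d(V_A)$ lies in $A$. Hence $C$ is minimal over $T+x$ and $f(C)=f(V_A)$.

If $f(V)<f(V_A)$, unite the path to $V$ with $C$. By Lemma 2.1(1), this gives a $d$-move from $C$, which is impossible. So $f(V)=f(V_A)$. It follows that $d\ge h$ and $V\subseteq V_A\subseteq D_d(A)\subseteq D_h(A)$. ∎

### 4.3 The Retraction

Let $\Gamma'(T)=W\setminus\Gamma(W\setminus T)$. A set $S$ is *stable* if $S=\Gamma(\Gamma'(S))$.

For $L\subseteq E\setminus W$, the *$L$-height* of $(T,e)$ is the height of $(T\cup L,e)$. A step $s'$ is *below* a step $s$ if its pair of ends is $\preceq$ that of $s$ and its $L$-height is no larger for any $L$.

**Proposition 4.6.** *There is a map $\rho$ onto the stable sets that fixes each of them, including $\emptyset$ and $W$, and satisfies $\rho(T)\preceq T$. For each step $s=(T,e)$, there is a path from $\rho(T)$ to $\rho(T+e)$ whose steps are below $s$.*

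*Proof.* We first prove the path property for $\Gamma$. Let $A=\Gamma(T)$. If $e\in A$, then $\Gamma(T+e)=A$. Otherwise $(A,e)$ is below $s$ by Lemma 2.1(1), and $\Gamma(T+e)=\Gamma(A+e)$. Let $A^*$ be an end of $(A,e)$ with the larger value. Every end $U$ of a step adding $x$ on the path of Lemma 4.5 contains $A^*$ and satisfies $f(U)+\eta_x\le f(A^*)+\eta_e$. Thus $U\preceq A^*$, since $f$ is integral. By submodularity, the inequality survives adding $L$ to both sets. So all these steps are below $s$.

Complementation in $W$ gives the same property for $\Gamma'$, and the property is preserved under composition. Put $\rho=(\Gamma\circ\Gamma')^{|W|+1}$. After one round the set is saturated, and further rounds can only shrink it. So the result is stable. ∎

## 5 Removing Flowers

In a star, $s$ cuts of order one can divide the edges into $2^s$ classes. We show that star-like structure is the only reason for a large number of classes, and that large stars contain irrelevant parts.

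A *flower of order $g$* consists of disjoint nonempty *petals* $H_1,\dots,H_m\subseteq W$ and a decomposition $P=P_0+P_1$. We require that $\operatorname{rank}P_1\le g$, and that $P_0$ has no nonzero entry between a petal and its complement in $E$. The *atoms* of a family of sets are the classes of elements that lie in exactly the same members.

### 5.1 Many Atoms Give a Flower

The first half of the next proof finds an invariant subspace close to an almost invariant one; compare Kazhdan and Polishchuk [16].

**Lemma 5.1.** *Let $S_1,\dots,S_s\subseteq W$ have values at most $b$, where $s\ge1$ and $b\ge\kappa$. All but $O(sb)$ of their atoms in $W$ are the petals of a flower of order $O(sb)$.*

*Proof.* Add $S_0=W$ to the family, take atoms in $E$, and put $g_0=2b(s+1)$. We first show that every union $T$ of atoms has $f(T)\le g_0$. For this purpose we may extend the field so that it contains a root of unity $\zeta\ne1$.

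Let $C=\{(Px,x)\}$, with coordinates indexed by the rows and columns of $P$. Let $C_T$ be its subspace supported on $T$. Then $f(T)$ is the codimension of $C_T\oplus C_{E\setminus T}$ in $C$.

Let $\gamma_i$ multiply the coordinates belonging to $S_i$ by $\zeta$, and let $G$ be the finite abelian group that these maps generate. Consider the metric $d(U,U')=\dim(U+U')-\dim(U\cap U')$. Every power of $\gamma_i$ preserves $C_{S_i}\oplus C_{E\setminus S_i}$. Hence $d(C,\gamma C)\le g_0$ for all $\gamma\in G$.

The function $U\mapsto\sum_{\gamma\in G}d(U,\gamma C)$ is $G$-invariant and submodular on the lattice of subspaces. Its smallest minimiser $C_0$ is therefore $G$-invariant. All summands are equal at $C_0$, so comparison with $U=C$ gives $d(C_0,C)\le g_0$.

The space $C_0$ is preserved by the projections $(\gamma_i-1)/(\zeta-1)$, and hence by the projection onto $T$. The vectors of $C\cap C_0$ whose projection onto $T$ lies in $C$ thus have codimension at most $d(C,C_0)$ in $C$. They belong to $C_T\oplus C_{E\setminus T}$. So $f(T)\le g_0$.

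Now choose a largest nonsingular submatrix $P[X,Y]$ such that no atom has both a row in $X$ and a column in $Y$. Its size is at most $g_0$. Take as petals the atoms in $W$ that avoid $X$ and $Y$. By maximality, $P$ agrees with
$$P'=P[\cdot,Y]\,P[X,Y]^{-1}P[X,\cdot]$$
between distinct petals. The entries of $P-P'$ between the union of the petals and its complement form a matrix of rank at most $3g_0$. Add this matrix to $P'$ to obtain $P_1$. ∎

### 5.2 Large Flowers Have an Irrelevant Petal

The use of tensor squares below follows the representative-set arguments of Kratsch and Wahlström [18].

**Lemma 5.2.** *There is a constant $c_0$ with the following property. Suppose that a $\kappa$-instance has a flower of order $g\ge\kappa$ with more than $c_0g^4$ petals. Then deleting the rows and columns of some nonempty $H\subseteq W$ gives a $\kappa$-instance $(f',W\setminus H)$, and every $N$-compression of the latter yields one of $(f,W)$.*

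*Proof.* Let $f_i$ be the matrix function of $P_0$ on $H_i$. After refining the petals, we may assume that $f_i$ is positive on nonempty proper subsets. Since $\sum_i f_i(T\cap H_i)\le f(T)+2g$, a set $T$ splits at most $f(T)+2g$ petals.

Write $P_1[x,y]=a(x)\cdot b(y)$ with $a(x),b(y)\in\mathbb F^g$. Let $G_i\subseteq\mathbb F^{2g}$ be spanned by the vectors $(a(x),0)$ and $(0,b(y))$ of the rows and columns of $H_i$. It is nonzero because $f(H_i)>0$. A set $Z$ disjoint from $H_i$ *spans* $H_i$ if $G_i\subseteq\sum_{H_l\subseteq Z}G_l$. In that case, $f(Z\cup H_i)$ equals the value of $Z$ after deleting $H_i$, and
$$f(Z\cup Q)\ge f(Z\cup H_i)+f_i(Q)\qquad\text{for all }Q\subseteq H_i.\tag{2}$$
Equality holds if $E\setminus(Z\cup H_i)$ also spans $H_i$. To see this, subtract combinations of rows and columns of petals in $Z$ to turn those of $Q$ into the corresponding parts of $P_0$. The two submatrices defining $f(Z\cup Q)$ become block triangular. They become block diagonal if the same can be done for $H_i\setminus Q$.

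*Choice of $H$.* Let $w_i$ be the least possible maximum height, with respect to $f_i$, of a path from $\emptyset$ to $H_i$. Start with $t=40g^2$ empty *kernels*, and scan the petals by decreasing $w_i$. Put $H_i$ into the first kernel $\mathcal K$ with $G_i\otimes G_i\not\subseteq\sum_{H_l\in\mathcal K}G_l\otimes G_l$. Each kernel receives at most $4g^2$ petals. So for $c_0=160$, some petal fits into no kernel. Stop at the first such petal and call it $H$, with space $G_H$ and height $w_H$.

However a kernel is divided into two groups of petals, one group spans $H$. Otherwise, choose for each group a linear form that vanishes on it but not on $G_H$. The tensor product of these forms vanishes on $G_l\otimes G_l$ for every petal of the kernel, but not on $G_H\otimes G_H$.

Put $W'=W\setminus H$. For a low set $T$ of $(f',W')$, let $T^\flat=T$ if $W'\setminus T$ spans $H$, and let $T^\flat=T\cup H$ otherwise. Call $T$ *rich* if there are at least $t-7g$ kernels whose petals inside $T$ span $H$. Low sets split at most $3g$ petals. So $T$ is rich if $W'\setminus T$ does not span $H$. It is also rich if $(T,e)$ is a low step and $W'\setminus(T+e)$ does not span $H$.

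Thus $\flat$ always puts $H$ on a side that spans it, and
$$f(T^\flat)=f'(T),\qquad f(W\setminus T^\flat)=f'(W'\setminus T).$$
Since $\flat$ is monotone, it preserves $\preceq$. Deletion does not increase values, so $(T\setminus H)^\flat\preceq T$ for every low $T\subseteq W$. A subset of $W'$ with $f'(T)=0$ would be low and have $f(T^\flat)=0$. So $(f',W')$ is a $\kappa$-instance.

*Claim: if $T$ is low and rich, then $H\subseteq\Gamma(T)$, where $\Gamma$ is taken in $(f,W)$.*

Let $S=\Gamma(T)$, so $f(S)\le f(T)\le3g$. The sets on its canonical path have values at most $4g$, and hence split at most $6g$ petals. For each kernel that witnesses richness, consider its petals inside $T$. Let $T_0$ be the first set on the path that contains all these petals for one kernel, and let $Z_0$ be their union.

At least $t-13g-1$ petals inside $T$, taken from other kernels, are disjoint from $T_0$. At most $6g+1$ petals are in progress at any step. So $2g+1$ of them are added during pairwise disjoint stretches of the path. One of these, $H_i$, is spanned by the earlier ones. By (2), some step adding an element of $H_i$ has drop at least $w_i\ge w_H$. Therefore $Z_0\subseteq D_{w_H}(S)$.

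Both $Z_0$ and the petals of another kernel span $H$. By the equality case of (2), there is a simple $w_H$-move from $Z_0$ to $Z_0\cup H$. Since $S$ is saturated, the claim follows from Lemma 4.4.

*Transfer.* By the claim, $\Gamma(T)=\Gamma(T^\flat)\preceq T^\flat$ for every low $T\subseteq W'$. For a low step $(T,e)$ of $W'$, there is a path from $\Gamma(T)$ to $\Gamma(T+e)$ in which every set is $\preceq T^\flat$ or $\preceq(T+e)^\flat$. Indeed, if $W'\setminus(T+e)$ spans $H$, apply the path property of $\Gamma$ from the proof of Proposition 4.6 to $(T,e)$. Otherwise $T$ is rich, and we apply it to $(T\cup H,e)$.

Given a compression of $W'$ with map $\rho'$, put $\rho(T)=\Gamma(\rho'(T\setminus H))$. Replace each link $(A,A',q)$ by $(\Gamma(A),\Gamma(A'),q^\flat)$. The facts just proved give the three conditions of Definition 2.3. ∎

By induction on $|W|$, it suffices to prove Theorem 2.4 when Lemma 5.2 does not apply. Lemma 5.1 then gives the following property.

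> **(P)** For $b\ge\kappa$, any $s\ge1$ subsets of $W$ with values at most $b$ have $O((sb)^4)$ atoms.

## 6 Counting Stable Sets

**Theorem 6.1.** *A $\kappa$-instance with property (P) has $2^{O(\kappa\log^2\kappa)}$ low stable sets.*

We build the two sides of a stable set in stages, beginning with their hardest parts. We then show that a stage which raises $f$ by $r$ can be described with $O(r\log^2\kappa)$ bits.

### 6.1 Stages

Let $S$ be low and stable. Put $L=\Gamma'(S)$ and $R=W\setminus S$, so that $\Gamma(L)=W\setminus R$ and $\Gamma(R)=W\setminus L$. Since $S\preceq L\preceq S$, we have $f(L)=f(S)$, and $L$ is a flat of $S$. The same holds for $R$ and $\Gamma(R)$.

Write $C_h=K_h(D_h(S))$. This is a flat of $S$, and by lifting it has a path to $S$ of drop less than $h$. Moreover, $C_{h'}\subseteq C_h$ for $h'\ge h$. Indeed, $f(C_h\cup C_{h'})\le f(C_h)$ by Lemma 2.1(1). If the inclusion failed, restricting that path to $C_h\cup C_{h'}$ would give an $h$-move from $C_h$.

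The *left stages* start with $A=\emptyset$ and maintain $A\subseteq S$ and $f(A)=\operatorname{rk}_S(A\cap L)$. By submodularity, $A$ and $A\cup L$ are then flats of $S$. If $L\not\subseteq A$, let the *threshold* $h$ be the least drop of a path from $A$ to $A\cup L$. Put
$$D=D_h(A,A\cup L)\supsetneq A,\qquad U=K_h(D),\qquad r=f(D)-f(A),$$
and continue with $U$ in place of $A$. The following facts hold by induction.

- *$U\subseteq C_h$.* The set $A$ lies in $C_{h'}\subseteq C_h$, where $h'$ is the previous threshold, or it is empty. So $C_h\cap(A\cup L)$ qualifies in the definition of $D$, and $D\subseteq C_h$.
- *The invariant is maintained.* Since $D$ is a flat of $S$, we have $f(U)=f(D)$. Every $Z\in[U\cap L,S]$ satisfies $f(Z)\ge f(Z\cup A)\ge f(D)$.
- *Thresholds decrease.* Lift the path from $D$ to $A\cup L$ by $U$. In particular, all thresholds are less than $\kappa+1$.
- *There is a path from $A$ through $D$ to $U$ of drop at most $h$.* Restrict the defining path to $D$ and append the simple moves to $U$.
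- *$r\ge1$.* Otherwise the path to $D$ would be an $h$-move from $A$.

The final set $A$ is saturated. To see this, fix $h$ and consider the set reached after all stages with threshold at least $h$. It is an $h$-closed flat with a path to $A$ of drop less than $h$. Hence the final set equals $\Gamma(L)=S$.

Define *right stages* for $R$ in the same way, and merge the two sequences by decreasing threshold. At any moment we have a current left set $A$ and a current right set $A'$.

**Lemma 6.2.** *Fix $A$, $A'$ and $r$. Over all low stable sets, a left stage that starts at $(A,A')$ and has increment $r$ can produce only $2^{O(r\log^2\kappa)}$ different sets $U$.*

By symmetry, the same holds for right stages. The increments are positive and sum to at most $2\kappa$. So there are $2^{O(\kappa)}$ choices for the sequence of sides and increments, and Theorem 6.1 follows. The next two subsections prove the lemma.

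### 6.2 The Easiest Solution as a Reference

Index the possible outcomes as $U_j$. For each, choose a stable set that produces it, with threshold $h_j$ and set $D_j$. Fix a path from $A$ to $D_j$ of drop at most $h_j$. Its seeds, of which there are between $1$ and $r$, are the *seeds of $j$*.

Put $M=W\setminus(A\cup A')$. Since $L$ is disjoint from $\Gamma(R)$, we have $D_j\setminus A\subseteq M$.

Let $h_0$ be the least threshold and $S_0$ a corresponding stable set. Let $e_0$ be the element for which $h_0-\eta_{e_0}$ is an integer. Choose $h^*<h_0$ so that $[h^*,h_0)$ contains no number in $\mathbb Z+\eta_e$ for any $e$. Put
$$M_1=(M\cap S_0)\setminus\{e_0\},\qquad M_2=(M\setminus S_0)\setminus\{e_0\}.$$
Both sets have value $O(\kappa)$. Restricting the remaining left and right stages of $S_0$ shows that both have paths from $\emptyset$ of drop at most $h^*$.

Call a pair $Y\subseteq Z$ *easy* if both sets minimise $f$ on $[Y,Z]$ and some path between them has heights at most $f(Y)+h^*$.

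**Lemma 6.3.**
1. *No set $D'$ with $A\subseteq D'\subsetneq D_j$ and $f(D')\le f(D_j)$ has a path to $D_j$ with heights at most $f(D_j)+h^*$.*
2. *If $(Y,Z)$ is easy, $A\subseteq Y$ and $D_j\subseteq Z$, then $D_j\subseteq Y$.*
3. *If $Z\supseteq A$, there are $O(f(Z)+\kappa)$ elements of $M\setminus Z$ such that every $D_j\not\subseteq Z$ contains one of them.*

*Proof.* 1. Let $T$ be the last set on such a path with $\operatorname{rk}_{D_j}(T)<f(D_j)$, or let $T=D'$ if there is none. Its hull is a proper flat of $D_j$, and all later steps have drop at most $h^*<h_j$. Lifting them contradicts the minimality of $D_j$.

2. For $T\in[Y,Z]$ we have $f(T\cap D_j)\le f(D_j)+f(T)-f(Y)$. If $D_j\not\subseteq Y$, restricting the easy path to $D_j$ therefore contradicts part 1.

3. Restrict the paths of $M_1$ and $M_2$ to $M_1\setminus Z$ and $M_2\setminus Z$. Take their seeds, together with $e_0$ if it lies in $M\setminus Z$. Suppose that $D_j$ avoids these elements but meets $M_l\setminus Z$. Apply Lemma 4.3 with $C=E\setminus D_j$ and take complements. The resulting path contradicts part 1. ∎

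Bounds on chains of equal cuts are a standard tool for bounding obstructions; see [12]. We need a polynomial bound on the number of pieces that are not easy.

**Lemma 6.4.** *Let $C_0\subset\dots\subset C_s$ be a maximal chain of minimisers of $f$ on $[C_0,C_s]$, with value $\ell\le b$, where $b\ge\kappa$. Only $O(b^3)$ of the* pieces *$C_t\setminus C_{t-1}$ meet $M$ and belong to a pair $(C_{t-1},C_t)$ that is not easy.*

*Proof.* For every set $T$, repeated use of submodularity gives
$$\sum_t\Big(f\big((T\cup C_{t-1})\cap C_t\big)-\ell\Big)\le f\big((T\cup C_0)\cap C_s\big)-\ell\le f(T)+\ell.$$
Since the chain is maximal, each piece split by $T$ contributes at least one. So $T$ splits at most $f(T)+b$ pieces. In particular, all but $O(b)$ of the pieces in question lie inside $M_1$ or inside $M_2$.

Fix $l\in\{1,2\}$ and let $N=M_l\cap(C_s\setminus C_0)$. It has a path from $\emptyset$ of drop at most $h^*$, whose sets have values $O(b)$. So only $O(b)$ pieces are in progress at any step.

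Suppose that $N$ contains more than a large constant times $b^3$ of our pieces. Then more than $f(N)^2$ of them are added during pairwise disjoint stretches of the path. By the Erdős–Szekeres theorem [10], more than $f(N)$ of these, say $Q_1,Q_2,\dots$, are added in the order of the chain or in the reverse order. After replacing the chain by the chain of its complements in $E$ if necessary, we may assume the former.

Put $X_t=Q_1\cup\dots\cup Q_{t-1}$. For some $t$ we have $\operatorname{rk}_N(X_{t+1})=\operatorname{rk}_N(X_t)$. Let $U=\operatorname{hull}_N(X_{t+1})$, and write $Q_t=C^+\setminus C^-$ with $C^-,C^+$ consecutive in the chain. For an end $T^*$ of a step $(T,x)$ with $x\in Q_t$, we obtain
$$\begin{aligned}
f(T^*)-\operatorname{rk}_N(T+x)&\ge f(T^*)-f(T^*\cup U)\\
&\ge f(T^*\cap U)-f(U)\\
&\ge f\big((T^*\cap U)\cup C^-\big)-\ell\\
&\ge f\big(C^-\cup(T^*\cap Q_t)\big)-\ell .
\end{aligned}$$
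The third line uses $f(T^*\cap U\cap C^-)\ge\operatorname{rk}_N(X_t)=f(U)$. The fourth follows by intersecting with the minimiser $C^+$. So the induced ordering of $Q_t$ shows that $(C^-,C^+)$ is easy, a contradiction. ∎

We also need two consequences of (P). The second uses Dudley's packing argument [9].

**Lemma 6.5.**
1. *Let $f(Y)\le b$, where $b\ge\kappa$. The union of any family of subsets of $W$ that are minimal over $Y$ is the union of $b^{O(1)}$ of its members.*
2. *Let $\mathcal C$ be a set of indices, let $u_j\in W$ for $j\in\mathcal C$, and let $0<\delta,\varepsilon<1$. Suppose that $u_j\notin U_i$ for at least $\delta|\mathcal C|^2$ pairs $(i,j)$. Then there are $I,J\subseteq\mathcal C$, both of size at least $(\delta\varepsilon/\kappa)^{O(1)}|\mathcal C|$, such that each $U_i$ with $i\in I$ contains $u_j$ for at most $\varepsilon|J|$ indices $j\in J$.*

*Proof.* 1. In an irredundant subfamily of size $m$, each member has a private element. Number the members in binary. For each bit, take the union of the members in which it is set. These $O(\log m)$ sets have values at most $b$ and separate the private elements. By (P), $m=O((b\log m)^4)$.

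2. Define the distance between two elements as the fraction of $i\in\mathcal C$ for which $U_i$ separates them. Put $\varepsilon'=\delta\varepsilon/8$. Choose a maximal set of *centres* at pairwise distance more than $\varepsilon'$, and let $m$ be its size. With positive probability, $O(\log m/\varepsilon')$ random sets $U_i$ separate all centres. So (P) gives $m\le(\kappa/\varepsilon')^{O(1)}$.

Assign each $j$ to a centre within distance $\varepsilon'$ of $u_j$. The centre of $j$ lies outside $U_i$ for at least a $3\delta/4$ fraction of the pairs. Hence some centre lies outside a $\delta/4$ fraction of the $U_i$ and has an assigned set $J$ of size at least $\delta|\mathcal C|/(4m)$. By Markov's inequality, at most a $\delta/8$ fraction of the $U_i$ separate this centre from $u_j$ for more than $\varepsilon|J|$ indices $j\in J$. Discard these, and let $I$ index the remaining sets that avoid the centre. ∎

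### 6.3 Proof of Lemma 6.2

Say that $i$ *misses* $j$ if some seed of $j$ lies outside $U_i$. We first pass to a family in which, of any two indices, one misses the other.

Suppose that neither of two distinct indices $i,j$ misses the other, and that $h_j\le h_i$. By Lemma 4.3, $D_j\subseteq U_i$, and hence $U_j\subseteq U_i$. Equal thresholds would force $U_i=U_j$, so $h_j<h_i$. Also, $U_j$ contains the seeds of $i$ and has the same value as $U_i$, so it is a flat of $U_i$.

The relation "$h_j<h_i$ and $U_j$ is a flat of $U_i$" is a strict partial order. In it we have $D_i\not\subseteq U_j$, since otherwise restricting the path from $A$ to $U_j$ would contradict the minimality of $D_i$. Refine any chain of this order to a maximal chain of minimisers. For each member $i$ other than the first, the last piece meeting $D_i$ is not easy, by Lemma 6.3(2). These pieces are distinct and meet $M$. By Lemma 6.4, chains have length $O(\kappa^3)$. It therefore suffices to bound the size of an antichain.

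We shrink the antichain repeatedly, losing a factor $\kappa^{O(1)}$ each time. Each round separates two seeds, finds a new common element, or halves the length of a chain. The halving is in the spirit of the usual derivation of Erdős–Hajnal bounds from large homogeneous pairs [13].

*Configurations.* We maintain a nonempty subset $\mathcal C$ of the antichain and a partition of $M$ into *regions*. Every region contains a seed of every $j\in\mathcal C$. Each region $Q$ has three sets
$$W\setminus Q\subseteq A_Q\subseteq Y_Q\subseteq Z_Q\subseteq W,$$
where $Y_Q$ and $Z_Q$ are minimal over $A_Q$. For a given region, let $u_j$ be the first seed of $j$ in $Q$, and let $F_j$ be the largest minimiser of $f$ on $[A_Q,A_Q\cup D_j]$. For all $j\in\mathcal C$ we require
$$A_Q\cap Q\subseteq D_j,\qquad F_j\subseteq Z_Q,\qquad u_j\notin Y_Q\setminus A_Q.$$
To *restart* a region means to set $Y_Q=A_Q$ and $Z_Q=\bigcup_{j\in\mathcal C}F_j$. We begin by restarting the single region $M$ with $A_M=W\setminus M$.

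Let $\lambda(Y,Z)$ be the largest number of non-easy consecutive pairs in a chain from $Y$ to $Z$ of sets minimal over $A_Q$. Concatenating chains gives $\lambda(Y,Y')+\lambda(Y',Z)\le\lambda(Y,Z)$.

*Rounds.* There are three kinds. In each of them $\mathcal C$ may shrink.

- A *split* divides $Q$ into $Q'=Q\cap U_i$ and $Q''=Q\setminus U_i$. We put $A_{Q'}=A_Q\cup Q''$ and $A_{Q''}=A_Q\cup Q'$, and restart both regions.
- A *gain* adds to $A_Q$ an element outside $Z_Q$ that lies in all remaining $D_j$, and restarts $Q$.
- A *halving* replaces a positive $\lambda(Y_Q,Z_Q)$ by at most half its value.

There are fewer than $r$ splits, since each region contains a seed.

To count gains, consider the *defect* $f(A_Q\cup D_j)-f(F_j)$. It is the largest decrease obtainable by removing elements outside $A_Q$ from $A_Q\cup D_j$. By submodularity, removing the same elements from a smaller set that contains them gives at least the same decrease. So the initial defect is at most $f(D_j)-f(A)=r$. For the same reason, the two defects after a split sum to at most the old defect: perform the two removals in turn. A gain lowers the defect, since the new element lies outside the largest minimiser $F_j$. Following an index that survives all rounds, we see that there are at most $r$ gains.

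It follows that $f(A_Q)\le b$ throughout, for some $b=O(\kappa^2)$. Along a chain of sets minimal over $A_Q$, the value of $f$ never increases, so it changes at most $b$ times. Applying Lemma 6.4 to each constant stretch gives $\lambda=O(b^4)$. At most $3r$ restarts occur, and each is followed by $O(\log\kappa)$ halvings in its region. Thus there are $O(r\log\kappa)$ rounds in total.

*A round is always available.* Let $|\mathcal C|\ge2$. Then $i$ misses $j$ for at least $|\mathcal C|^2/4$ ordered pairs. So for some region $Q$, one of the following holds for a $\delta=1/(8r)$ fraction of all pairs.

**Case 1: $U_i$ contains some but not all seeds of $j$ in $Q$.** Choose an $i$ for which this holds for a $\delta$ fraction of the $j$. Keep these $j$ and split $Q$ by $U_i$.

**Case 2: $u_j\notin U_i$.** Let $m=\kappa^{O(1)}$ be the bound of Lemma 6.5(1). Take $I$ and $J$ from Lemma 6.5(2) with $\varepsilon=1/(2m)$, and put
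$$Y'=Y_Q\cup\bigcup_{i\in I}F_i .$$
Some nonempty $I_0\subseteq I$ of size at most $m$ gives the same union. Remove from $J$ every $j$ with $u_j\in\bigcup_{i\in I_0}U_i$. At least half of $J$ remains. For the remaining $j$ we have $u_j\notin A_Q$, because $A_Q\cap Q\subseteq D_i$. Consequently $u_j\notin Y'$.

Both $(I,Y_Q,Y')$ and $(J,Y',Z_Q)$ are now valid choices for $(\mathcal C,Y_Q,Z_Q)$. If $\lambda(Y_Q,Z_Q)>0$, one of them is a halving.

Otherwise $(Y_Q,Z_Q)$ is easy. For $j\in J$ we have $D_j\not\subseteq Y_Q$, so $D_j\not\subseteq Z_Q$ by Lemma 6.3(2). By Lemma 6.3(3), an $\Omega(1/b)$ fraction of these $D_j$ share an element outside $Z_Q$. This is a gain.

Every round keeps a $\kappa^{-O(1)}$ fraction of $\mathcal C$, and the process can only end with $|\mathcal C|=1$. So the antichain has size $\kappa^{O(r\log\kappa)}$. ∎

### 6.4 Proof of Theorem 2.4

By Section 5 we may assume (P). Let $\rho$ be the map of Proposition 4.6. Theorem 6.1 bounds the number of its values on low sets, so it remains to find few links.

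Call a low step *good* if it has the form $(A\cup Z,e)$, where

- $A\subseteq A'$ are low stable sets and $e\in A'\setminus A$;
- $Z$ is a low stable set of the $4\kappa$-instance $(f,W^*)$, with $W^*=A'\setminus(A+e)$.

This instance inherits (P). By Theorem 6.1, there are at most $|W|\,2^{O(\kappa\log^2\kappa)}$ good steps. For each good step $(T,e)$, take the link $(\rho(T),\rho(T+e),\{T,T+e\})$. Proposition 4.6 gives conditions (1) and (2) of Definition 2.3.

We prove condition (3) by induction on the height of a low step $s=(T,e)$. Take the path below $s$ from $A=\rho(T)$ to $A'=\rho(T+e)$.

Suppose that it adds $e$. Then its sets have the form $A\cup Z$ or $(A+e)\cup Z$ with $Z\subseteq W^*$. Apply Proposition 4.6 for $W^*$ to these sets $Z$, replacing each step inside $W^*$ by the corresponding path. The endpoints $A$ and $A'$ do not change. By submodularity, the relations $\preceq$ and "below" in $W^*$ imply those in $W$ after a fixed subset of $W\setminus W^*$ is added. So the new path is still below $s$. At the step adding $e$, both $Z$ and $W^*\setminus Z$ were differences of low sets and had values at most $2\kappa$. That step has therefore become good.

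In either case, every step that adds an element other than $e$ has strictly smaller height than $s$, because the numbers $\eta$ are distinct. The induction hypothesis applies to these steps. Since $\rho$ fixes $A$ and $A'$, concatenating the resulting sequences of links proves condition (3) for $s$. ∎

## 7 Conclusions

We have reduced the parameter dependence of five layout problems from $2^{O(k^2)}$ to $2^{O(k\log^2k)}$ with a single algorithm, and removed the dependence on the field for represented matroids.

Three questions remain open. The first is whether $2^{O(k)}$ is possible. Our algorithm always keeps a smallest equivalent table, so any improvement of Theorem 2.4 improves its running time without changing it. The second concerns the polynomial factor, which we have not optimised and which is far from the linear dependence achieved by typical sequences. The third is whether the result extends to connectivity functions given by an oracle. Sections 4 and 6 use only symmetry, submodularity and property (P), whereas Sections 3 and 5 need a linear representation.
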